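\documentclass[11pt,fleqn]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{{\cal H}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\YY}{{\cal Y}}
\newcommand{\ZZ}{{\cal Z}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\Index}{{\rm Index}\,}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\QED}{{\hfill $\Box$}\vskip 6pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The Atiyah-Singer Index Formula for Subelliptic Dirichlet Problems
with Characteristic and Rough Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
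We solve the index problem for maximally hypoelliptic systems with Dirichlet
boundary conditions. The operator may be built from any vector fields that
satisfy H\"ormander's condition, and the domain may be any open set on which
Hardy's inequality holds. This includes every smooth domain in a contact
manifold, whatever its characteristic set, and also domains with corners or
fractal boundary.

Blowing up the operator and the domain together gives a compact family of model
Dirichlet problems on homogeneous spaces of a nilpotent group. We prove that the
original problem is Fredholm exactly when each model is invertible. The
multiplicative commutator of the model operators with a Bott element is then a
$K^1$-cocycle, and the Atiyah-Singer formula for this cocycle gives the index.
\end{abstract}

\section{Introduction}

In [Er], van Erp expressed the index of a Heisenberg elliptic operator $P$ on a
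closed contact manifold in terms of its model operators $P_x$. Each $P_x$ is an
invertible operator on a Heisenberg group, and the quotients
$\pi(P_x)\pi(P_x^{op})^{-1}$ form a cocycle in $K^1(M)$ to which the
Atiyah-Singer formula applies. Baum and van Erp [BE] admitted bundle
coefficients, and Goffeng and Kuzmin [GK] treated Carnot manifolds. Mohsen [Mo1],
using the calculus of [AMY], reached all maximally hypoelliptic operators with
maximally hypoelliptic adjoint. His formula involves the inverse of a Connes-Thom
isomorphism.

All of these theorems concern closed manifolds. For elliptic operators, boundaries
were dealt with by Atiyah and Bott [AB]. In the subelliptic case there is a new
obstacle, the {\em characteristic points}, at which all the vector fields that
make up $P$ are tangent to the boundary. They cannot be avoided: every embedded
two-sphere in a cooriented contact three-manifold has some. Jerison [Je1] showed
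that boundary regularity can fail at such points even for the sublaplacian, and
Street's general theory of maximally subelliptic boundary problems [St2], [St3] is
developed away from them.

Here we give a Fredholm criterion and an index formula that allow characteristic
points, and need no smoothness of the boundary. Let $X_1,\ldots,X_k$ be
H\"ormander vector fields on a closed manifold $M$, let $P$ be a system of order
$2m$ in the $X_i$, and let
\[ P_\Omega\;\colon\; W_0^m(\Omega)\to W_0^m(\Omega)^* \]
be its Dirichlet realization on an open set $\Omega$ that satisfies Hardy's
inequality. We magnify $M$ and $\Omega$ around moving points. The limits form a
compact space $\YY$. A point $y\in\YY$ determines an open subset of a homogeneous
space of a nilpotent group, and a Dirichlet problem with frozen coefficients on
that subset. We encode this problem in a bounded operator $T_y$ on $L^2$.

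The first result (Theorem \ref{thm:fred}) is that $P_\Omega$ is Fredholm if and
only if $P$ and $P^*$ satisfy the interior maximal estimate and every boundary
model $T_y$ is invertible. No uniform bound on the inverses is assumed. The second
(Theorem \ref{thm:index}) is that the operators
\[ a(P)=b\,T_y^{-1}\,b^{-1}\,T_y , \]
where $b$ is multiplication by a Bott element, form a $K^1$-cocycle. By purely
topological operations it gives a class $[\sigma(P,\Omega)]\in K^0(T^*M)$, and
\[ \Index P_\Omega=\int_{T^*M}\Ch(\sigma(P,\Omega))\wedge{\rm Td}(M). \]
If $\Omega=M$ we are in the setting of [Mo1], and no Connes-Thom map has to be
inverted. If the $X_i$ span $TM$, the theorems apply to non-coercive elliptic
systems on Lipschitz domains, and on fractal domains such as the snowflake.

\vskip 6pt

Several ingredients are borrowed. Fredholm criteria in terms of limit operators
have a long history (see [CNQ]). The nested localization that removes the
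uniformity hypothesis is an idea of Lindner and Seidel [LS], and the weighted
norms in which we carry it out go back to Kondrat'ev [Ko]. Tangent cones at moving
points were identified by Mohsen [Mo2], and our specialization map is the analog
of the excision map in [Mo1]. The commutator is what Poincar\'e duality [Ka]
becomes in Cuntz's picture of $KK$-theory [Cu]. The analytic fact that connects
them is Proposition \ref{prop:conv}: under magnification the operators converge
only strongly, but their commutators with functions converge in norm. This takes
the place of a pseudodifferential calculus at the boundary.

We treat only Dirichlet conditions. In step three or more, we do not claim that
every smooth domain satisfies Hardy's inequality. Like the cocycle of [Er], ours
contains the inverses of the model operators, and we obtain the index in closed
form only for twisted sublaplacians.

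\vskip 6pt

Sections \ref{sec:geom} and \ref{sec:dir} introduce the models, and section
\ref{sec:conv} proves that the rescaled operators converge to them. The theorems
are stated in section \ref{sec:main}, together with two examples. They are proved
in the last two sections.

\section{H\"ormander vector fields and tangent domains}\label{sec:geom}

Throughout, $M$ is a closed connected manifold with a smooth positive density
$\mu$, and $X_1,\ldots,X_k$ are real vector fields whose brackets of length
$\le s$ span $TM$. We write $\dist$ for the Carnot-Carath\'eodory distance and
$B(x,r)$ for its balls. We fix an open set $\Omega\subseteq M$ and put
\[ d(x)=\min\{1,\dist(x,M\setminus\Omega)\}. \]

Let $\Lg$ be the free nilpotent Lie algebra of step $s$ on $k$ generators. Choose
a basis $e_I$ of iterated brackets, declare it orthonormal, and let $X_I$ be the
corresponding bracket of the $X_i$, of length $|I|$. If $\dim\Lg$ is even we add a
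central basis vector, with corresponding vector field zero. Thus $\dim \Lg$ is
odd. Let $G$ be the simply connected group of $\Lg$. For $0<r\le1$ and $v\in\Lg$
put
\[ X^r(v)=\sum v_I\,r^{|I|}X_I,\qquad \Lh_{x,r}=\{v\in\Lg: X^r(v)(x)=0\}. \]
The isomorphism $\Lh_{x,r}^\perp\cong T_xM$ defines a Riemannian metric $g_r$. For
$r\le\rho$ we have $(\rho/r)^2g_\rho\le g_r\le(\rho/r)^{2s}g_\rho$.

We use the scaling theorem of Nagel, Stein and Wainger [NSW], in the form given in
[St1]. Let $\BB$ be the Euclidean unit ball. There are $c>0$ and charts
$\psi=\psi_{x,r}\colon\BB\to B(x,r)$, with $\psi(0)=x$ and
$\psi(\frac12\BB)\supseteq B(x,cr)$, such that the following holds uniformly in
$(x,r)$. The fields $\psi^*X^r(e_I)$ are bounded in $C^\infty$ and span uniformly,
and $\psi^*\mu$ is a constant multiple of a density whose logarithm is bounded in
$C^\infty$. Moreover $\mu$ is doubling. We record four consequences, with
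constants independent of $x$ and $r$.

\begin{itemize}
\item[(S1)] $(M,g_r)$ has bounded geometry, and the fields $X^r(e_I)$ have bounded
covariant derivatives of all orders.
\item[(S2)] If $t=\dist_{g_r}(x,x')$, then
$rt\le\dist(x,x')\le Cr\max\{t,t^{1/s}\}$.
\item[(S3)] Every subset of $M$ has a cutoff function $\chi$, equal to $1$ on the
subset and supported in its $r$-neighborhood, with
$|X^\alpha\chi|\le C_\alpha r^{-|\alpha|}$. There are also partitions
$\sum\theta_i^2=1$ with the same bounds, whose supports have diameter $\le r$ and
bounded overlap.
\item[(S4)] For some $\epsilon>0$, the norm of a function $f$ in the Sobolev space
$H^\epsilon(\frac12\BB)$ is bounded by the norms of $f$ and of the
$\psi^*(rX_i)f$ in $L^2(\BB)$.
\end{itemize}
Here $X^\alpha$ is a word of length $|\alpha|$ in the $X_i$. Property (S4) is
H\"ormander's estimate [Ho], whose constants are uniform for bounded, uniformly
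spanning families [St1].

For a subalgebra $\Lh\subseteq\Lg$, let $N=\exp(\Lh)\backslash G$, with base point
$o$. The right action of $G$ gives vector fields $Y(v)$ on $N$, and we write $Y_i$
for those of the generators. They define a metric $g$ as above. Let $\nu$ be the
invariant density that agrees with ${\rm vol}_g$ at $o$. Put
$c_{x,r}=({\rm vol}_{g_r}/\mu)(x)$.

\begin{lemma}\label{lem:blow}
Every sequence $(x_j,r_j)$ with $r_j\to0$ has a subsequence with the following
properties. We have $x_j\to x$, and $\Lh_{x_j,r_j}$ converges to a subalgebra
$\Lh$. There are relatively compact open sets $N_j$ that exhaust
$N=\exp(\Lh)\backslash G$, and open embeddings $\Phi_j\colon N_j\to M$ with
$\Phi_j(o)=x_j$ and with images shrinking to $x$, such that
\[ \Phi_j^*X^{r_j}(v)\to Y(v),\qquad c_{x_j,r_j}\Phi_j^*\mu\to\nu
\qquad\mbox{in } C^\infty_{loc}. \]
Finally, there is an open set $D\subseteq N$ such that, locally uniformly,
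\[ \min\{1,\dist_{g_{r_j}}(\Phi_j(\cdot),M\setminus\Omega)\}\to
   \min\{1,\dist_g(\cdot,N\setminus D)\}. \]
\end{lemma}
{\bf Proof.}
By (S1) and the Cheeger-Gromov compactness theorem [Ham], a subsequence of
$(M,g_{r_j},x_j)$ converges smoothly to a complete pointed manifold $(N,g,o)$, by
means of embeddings $\Phi_j$. Their images eventually contain $B(x_j,Rr_j)$ for
each $R$, and they shrink to $x$ if $N_j$ grows slowly enough. By Arzel\`a-Ascoli
we may assume that the fields and the densities converge too. We may also assume
that the sets $\Phi_j^{-1}(M\setminus\Omega)$ converge to a closed set
$N\setminus D$ in the local Hausdorff sense.

The limit fields are bounded, hence complete, and they span $TN$. A bracket of
length $s+1$ of the $rX_i$ has $g_r$-length $O(r)$, so $v\mapsto Y(v)$ is a Lie
algebra homomorphism. Therefore $G$ acts transitively on $N$, and the stabilizer
of $o$ has Lie algebra $\Lh=\lim\Lh_{x_j,r_j}$. The limit density is invariant
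because ${\rm div}_\mu X^r(v)=O(r)$.

A loop in $N$ is mapped by $\Phi_j$ into $B(x_j,Rr_j)$ for some fixed $R$. It
contracts in the image of the chart $\psi_{x_j,Rr_j/c}$, which lies in
$\Phi_j(N_j)$ for large $j$. So $N$ is simply connected, and the stabilizer is
$\exp(\Lh)$.
\QED

We call such a subsequence a {\em blow-up sequence}, and $y=(x,\Lh,D)$ its limit.
Let $\YY$ be the set of all limits. We call $y$ a {\em boundary model} if
$\emptyset\ne D\ne N$. Put
\[ \ZZ=\YY\cup (M\times(0,1]). \]
To give $\ZZ$ a topology, embed it in
$M\times[0,1]\times{\rm Gr}(\Lg)\times C(\Lg)$, where $C(\Lg)$ has the topology of
locally uniform convergence. The point $(x,r)$ goes to $(x,r,\Lh_{x,r},\delta)$,
where
\[ \delta(v)=\min\{1,\dist_{g_r}(\exp(X^r(v))x,M\setminus\Omega)\}. \]
The point $y$ goes to $(x,0,\Lh,\delta)$, where
$\delta(v)=\min\{1,\dist_g(o\exp v,N\setminus D)\}$. By Lemma \ref{lem:blow}, a
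blow-up sequence converges to its limit in this topology, and $\ZZ$ is a
metrizable compactification of $M\times(0,1]$. It follows that

\begin{itemize}
\item[(C)] a function on $\ZZ$ is continuous if it is continuous on
$M\times(0,1]$, and converges to its value at $y$ along each blow-up sequence with
limit $y$.
\end{itemize}

\noindent{\bf Example: smooth domains in contact manifolds.}
Suppose that the $X_i$ span a contact distribution, and that $\Omega=\{\rho>0\}$
for a smooth defining function $\rho$. Then $N$ is the osculating Heisenberg group
at $x$, with coordinates $(z,t)$. In Darboux coordinates we can take
$\Phi_j(z,t)=x_j\cdot(r_jz,r_j^2t)$. Taylor's formula gives
\[ \rho\circ\Phi_j=\rho(x_j)+r_j\ell_j(z)+r_j^2(a_xt+Q_x(z)+o(1)), \]
with $\ell_j$ linear and $Q_x$ quadratic. Divide by the largest of $|\rho(x_j)|$,
$r_j|\ell_j|$, $r_j^2$, and pass to the limit. The last term survives only if $x$
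is a characteristic point, and then $a_x\ne0$. So the domain of a boundary model
is either a vertical half-space $\{\ell(z)+c>0\}$ or, at a characteristic point, a
paraboloid
\[ \{a_xt+Q_x(z)+\ell(z)+c>0\}. \]

\section{The Dirichlet problem and its model operators}\label{sec:dir}

Let $E$ be a hermitian bundle with a unitary connection, and write $\nabla^\alpha$
for words in the operators $\nabla_i=\nabla_{X_i}$. The Sobolev space $W^l(M)$ is
the completion of $C^\infty(M,E)$ in the norm
$\|u\|_l^2=\sum_{|\alpha|\le l}\|\nabla^\alpha u\|^2$. Its antidual is
$W^{-l}(M)$, and $W^l_0(\Omega)$ is the closure of $C_c^\infty(\Omega,E)$ in it.
The inclusion $W^{l+1}\subset W^l$ is compact. By Rothschild and Stein [RS],
\begin{equation}\label{eq:RS}
\|u\|_l\approx\|\Delta^{l/2}u\|,\qquad
\Delta=1+\sum\nabla_i^*\nabla_i,\qquad l=0,1,2,\ldots
\end{equation}

Fix $m\ge1$. Let $V=\bigoplus_{|\alpha|\le m}E$ and
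$Ju=(\nabla^\alpha u)_{|\alpha|\le m}$. Every operator on $E$ of order $2m$ in the
$X_i$ can be written as
\[ P=J^*AJ,\qquad A\in C^\infty(M,{\rm End}\,V). \]
The form $\ang{AJu,Jv}$ defines the Dirichlet realization $P_\Omega$, from
$W_0^m(\Omega)$ to its antidual. The {\em interior maximal estimate} is
\begin{equation}
\|u\|_m\le C(\|Pu\|_{W^{-m}(M)}+\|u\|_0),\qquad u\in C_c^\infty(\Omega,E).
\tag{M}
\end{equation}
It holds if $P$ is maximally hypoelliptic near $\overline\Omega$, a property that
is characterized in [AMY] by a Rockland condition.

{\em From now on we assume Hardy's inequality},
\begin{equation}
\sum_{|\alpha|\le m}\|d^{|\alpha|-m}\nabla^\alpha u\|\le C\|u\|_m,
\qquad u\in C_c^\infty(\Omega,E). \tag{H}
\end{equation}
It is trivial for $\Omega=M$. The next proposition supplies other examples. The
proof of its first part is that of [Haj] and [ER].

\begin{proposition}
Suppose that $\mu(B(x,r)\setminus\Omega)\ge c\,\mu(B(x,r))$ for all
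$x\in\partial\Omega$ and $r>0$. Then {\rm (H)} holds. This is the case if $\Omega$
is a smooth domain and, at each boundary point, one of the fields $X_i$,
$[X_i,X_j]$ is transverse to $\partial\Omega$. In particular it is the case for
every smooth domain in a contact manifold.
\end{proposition}
{\bf Proof.}
Let $x\in\Omega$ be at distance $\rho$ from the complement. Then $u$ vanishes on a
fixed fraction of $B(x,2\rho)$. Apply Jerison's $L^1$ Poincar\'e inequality [Je2]
on the balls $B(x,2^{1-i}\rho)$, $i\ge0$, and sum. This bounds $|u(x)|$ by $C\rho$
times the largest mean of $|\nabla u|=\sum|\nabla_iu|$ over these balls. On them
$d\le Cd(x)$. So for $l\ge1$ the function $d^{-l}|u|$ is dominated by the maximal
function of $d^{1-l}|\nabla u|$, and $\|d^{-l}u\|\le C\|d^{1-l}\nabla u\|$.
Iteration gives (H).

For the second claim, let $f$ be a defining function and $x\in\partial\Omega$. We
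have $|df(x)|_{g_r}\ge cr^2$, while $|X^r(e_I)X^r(e_{I'})f|\le Cr^2$ everywhere.
So in the chart $\psi_{x,r}$ the function $f/|df(x)|_{g_r}$ is bounded in $C^2$,
vanishes at $0$, and has gradient bounded below there. The complement of $\Omega$
therefore contains a Euclidean ball of fixed radius in this chart.
\QED

We now replace $P_\Omega$ by an operator on $L^2$. Let $\Pi$ be the orthogonal
projection of $L^2(M,V)$ onto $\HH=JW_0^m(\Omega)$, and put
\[ T=\Pi A\Pi+1-\Pi. \]
Since $J$ is an isometry, $P_\Omega$ is unitarily equivalent to $T|_\HH$. So
$P_\Omega$ is Fredholm exactly when $T$ is, and the indices agree.

Let $\Pi^M$ be the projection for $\Omega=M$. For $\phi\in C^\infty(M)$ the map
$u\mapsto\phi Ju-J(\phi u)$ involves only derivatives of order $<m$, and so is
compact on $W^m(M)$. Therefore $(1-\Pi)\phi\Pi$ is compact, and so is
$(1-\Pi)\phi\Pi^M$ if $\supp\phi\subset\Omega$. The identities
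\begin{align}
[\Pi,\phi]&=((1-\Pi)\bar\phi\Pi)^*-(1-\Pi)\phi\Pi, \label{eq:id1}\\
(\Pi^M-\Pi)\phi&=(1-\Pi)[\Pi^M,\phi]+(1-\Pi)\phi\Pi^M \label{eq:id2}
\end{align}
show that $T$ commutes with $C(M)$ modulo compact operators, and that
$(\Pi^M-\Pi)\phi$ is compact for $\phi\in C_c^\infty(\Omega)$.

For $y=(x,\Lh,D)\in\YY$ and $v\colon N\to E_x$, let $J_yv$ be the $V_x$-valued
function with components $Y^\alpha v$ for $|\alpha|=m$, and $0$ for $|\alpha|<m$.
Let $\Pi_y$ be the projection of $L^2(N,V_x)$ onto the closure $\HH_y$ of
$J_yC_c^\infty(D,E_x)$. The {\em model operator} at $y$ is
\[ T_y=\Pi_yA(x)\Pi_y+1-\Pi_y . \]
It is invertible exactly when the Dirichlet problem on $D$ for the frozen
principal part $J_y^*A(x)J_y$ is uniquely solvable in the homogeneous Sobolev
space. We write $\Pi^N$ for the projection obtained when $D$ is replaced by $N$.

\section{Convergence to the model operators}\label{sec:conv}

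Fix a blow-up sequence with limit $y=(x,\Lh,D)$, and a unitary trivialization of
$E$ near $x$. The map $f\mapsto(\Phi_j^*\mu/\nu)^{1/2}\Phi_j^*f$ is unitary from
$L^2(\Phi_j(N_j),V)$ to $L^2(N_j,V_x)$. Both orthogonal complements are infinite
dimensional, so we can extend it to a unitary
\[ U_j\;\colon\; L^2(M,V)\to L^2(N,V_x). \]
For an operator $S$ on $L^2(M,V)$ we write $S_j=U_jSU_j^{-1}$. Because the images
of the $\Phi_j$ shrink to a point, $U_j^{-1}f\to0$ weakly for every $f$. Hence
\begin{equation}\label{eq:cpt}
S_j\to0 \mbox{ strongly if $S$ is compact.}
\end{equation}

\begin{proposition}\label{prop:conv}
{\rm (a)} $\Pi_j\to\Pi_y$, $T_j\to T_y$ and $T_j^*\to T_y^*$ strongly.

{\rm (b)} For $\phi\in C_c^\infty(N)$, the operators $[\Pi_j,\phi]$ and
$[T_j,\phi]$ converge in norm to $[\Pi_y,\phi]$ and $[T_y,\phi]$, which are
compact.

{\rm (c)} For $\phi\in C_c^\infty(D)$, the operators $(\Pi^M_j-\Pi_j)\phi$
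converge in norm to $(\Pi^N-\Pi_y)\phi$, which is compact.
\end{proposition}

The proof needs some notation and a lemma. For a section $u$ of $E$ let
$\tilde u=c_{x_j,r_j}^{-1/2}r_j^{-m}\Phi_j^*u$. Let $\tilde\nabla^\alpha$ be the
pull-back of $r_j^{|\alpha|}\nabla^\alpha$; its coefficients converge to those of
$Y^\alpha$ in $C^\infty_{loc}$. Up to a factor that tends to $1$ in
$C^\infty_{loc}$, we have
\[ U_jJu=(r_j^{m-|\alpha|}\tilde\nabla^\alpha\tilde u)_{|\alpha|\le m}
\quad\mbox{on } N_j. \]
Call a bounded sequence $u_j\in W^m(M)$ {\em tame} if
$\tilde\nabla^\alpha\tilde u_j$ is bounded in $L^2_{loc}(N)$ for all
$|\alpha|\le m$. In that case, along a subsequence, $\tilde u_j$ converges weakly
in $L^2_{loc}$ to some $v$, we have $Y^\alpha v\in L^2_{loc}$ for $|\alpha|\le m$,
and $U_jJu_j\to J_yv$ weakly. For $\phi\in C_c^\infty(N)$ put
$\phi^j=\phi\circ\Phi_j^{-1}$.

\begin{lemma}\label{lem:split}
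Let $u_j\in W_0^m(\Omega)$ with $\|u_j\|_m\le1$. For every integer $R\ge1$ we can
write $u_j=u_j'+u_j''$, with both terms bounded in $W^m(M)$ independently of $j$
and $R$, so that

{\rm (1)} $u_j'$ is tame, and if $D=N$ then the limits $v$ of $\tilde u_j'$ have
$Y^\alpha v\in L^2(N)$ for $|\alpha|\le m$;

{\rm (2)} $\lim_{R\to\infty}\limsup_j\|U_jJu_j''\|_{L^2(K)}=0$ for each compact
$K\subset N$;

{\rm (3)} $\phi^ju_j'\in W_0^m(\Omega)$ for $\phi\in C_c^\infty(N)$ and $j$ large.

\noindent If $D\ne N$ we can take $u_j''=0$.
\end{lemma}
{\bf Proof.}
If $D\ne N$, then $d\le C_Kr_j$ on $\Phi_j(K)$ by (S2). So (H) shows that $u_j$
itself is tame.

Let $D=N$. Then $\supp\phi^j\subset\Omega$ for large $j$, which gives (3). Put
$\rho=Rr_j$, and let $u_j''$ be the spectral projection of $u_j$ onto
$\{\Delta\le\rho^{-2}\}$. By (\ref{eq:RS}),
\[ \|u_j'\|_l\le C\rho^{m-l}\quad(l\le m),\qquad
   \|u_j''\|_m+\rho\|u_j''\|_{m+1}\le C. \]
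The first estimate gives
$\limsup_j\|\tilde\nabla^\alpha\tilde u_j'\|_{L^2(K)}\le CR^m$ with $C$
independent of $K$. This proves (1). By the second estimate and (S4), the unitary
transform of $Ju_j''$ to the chart $\psi_{x_j,\rho}$ is bounded in
$H^\epsilon(\frac12\BB)$, and hence in $L^q(\frac12\BB)$ for some $q>2$. In this
chart $\Phi_j(K)$ lies in the ball of radius $C_K/R$ about $0$, because
$g_\rho\le R^{-2}g_{r_j}$. H\"older's inequality gives (2).
\QED

\noindent{\bf Proof of Proposition \ref{prop:conv}.}
Strong convergence $\Pi_j\to\Pi_y$ is equivalent to two statements (see [Mos]):
every element of $\HH_y$ is a norm limit of elements of $U_j\HH$, and every weak
limit point $f$ of a bounded sequence $U_jJu_j\in U_j\HH$ lies in $\HH_y$.

For the first, let $v\in C_c^\infty(D,E_x)$ and define $u_j$ by $\tilde u_j=v$.
Then $u_j$ is supported in $\Omega$ for large $j$, and $U_jJu_j\to J_yv$.

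For the second, note that $J_yv\in\HH_y$ whenever $v$ has compact support in $D$
and $Y^\alpha v\in L^2$ for $|\alpha|\le m$. Indeed, iterated commutators of
Friedrichs mollifiers with smooth vector fields are uniformly bounded on $L^2$, so
$J_yv$ is a weak limit of elements of $J_yC_c^\infty(D)$. If $D=N$ the support
condition can be dropped, because $N$ has bounded geometry and is exhausted by
cutoff functions with bounded derivatives.

Suppose that $D=N$. Lemma \ref{lem:split} and a diagonal subsequence give
$f=J_yv_R+f_R$ for every $R$, with $J_yv_R\in\HH_y$. The $f_R$ are bounded and
tend to $0$ in $L^2_{loc}$. So $f$ lies in the weak closure of $\HH_y$, which is
$\HH_y$.

Suppose that $D\ne N$. Then $u_j$ is tame and $f=J_yv$. On the image of a compact
subset of $N\setminus D$ we have $d/r_j\to0$ uniformly, so $v=0$ almost everywhere
off $D$, by (H). A locally integrable derivative along a smooth vector field
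vanishes almost everywhere on the zero set of the function. Applying this $m$
times, we find that $f=0$ off $D$. For $0<a<1$, multiply two cutoffs from (S3) to
get a function $\chi_j$ with
\[ \chi_j=1\mbox{ on }\{d\ge2ar_j\}\cap B(x_j,r_j/a),\qquad
\supp\chi_j\subseteq\{d\ge ar_j\}\cap B(x_j,2r_j/a). \]
Since $d(x_j)\le Cr_j$, we have $|X^\alpha\chi_j|\le Cd^{-|\alpha|}$ with $C$
independent of $a$. By (H), $\|\chi_ju_j\|_m\le C$. For fixed $a$ the sequence
$\chi_ju_j$ is tame, and by (S2) its supports pull back into one compact subset of
$D$. So a weak limit point $f_a$ of $U_jJ(\chi_ju_j)$ lies in $\HH_y$. The $f_a$
are bounded and vanish off $D$. On any given compact subset of $D$ they agree with
$f$ when $a$ is small. Thus $f_a\to f$ weakly as $a\to0$, and $f\in\HH_y$.

Since $A_j\to A(x)$ and $A_j^*\to A(x)^*$ strongly, (a) follows.

For (b), put $L_j=(1-\Pi_j)\phi\Pi_j$ and $L=(1-\Pi_y)\phi\Pi_y$. We claim that
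the sequence $L_jf_j$ is precompact whenever $\|f_j\|\le1$. Write
$\Pi_jf_j=U_jJu_j$ and apply Lemma \ref{lem:split}. By (3),
\[ L_jf_j=(1-\Pi_j)U_j\big(\phi^jJu_j'-J(\phi^ju_j')\big)
          +(1-\Pi_j)\phi\,U_jJu_j''. \]
The vector $U_j(\phi^jJu_j'-J(\phi^ju_j'))$ is a combination of the
$\tilde\nabla^\alpha\tilde u_j'$ with $|\alpha|<m$. Its coefficients converge
uniformly and are supported in $\supp\phi$. By (1) and (S4) these vectors form a
precompact sequence, and by (a) so do their images under $1-\Pi_j$. By (2), the
upper limit of the norms of the second term is as small as we like if $R$ is
large. This proves the claim.

By (a), $L_j\to L$ and $L_j^*\to L^*$ strongly. Given a bounded sequence $f_i$,
choose increasing $j(i)$ with $L_{j(i)}f_i-Lf_i\to0$. The claim then shows that
$L$ is compact. If $f_j\to f$ weakly along a subsequence, then $L_jf_j\to Lf$
weakly, hence in norm by the claim, and so $(L_j-L)f_j\to0$. Therefore
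$\|L_j-L\|\to0$. Now (\ref{eq:id1}) gives the statement about $[\Pi_j,\phi]$. The
statement about $[T_j,\phi]$ follows from
\[ [T_j,\phi]=[\Pi_j,\phi]A_j\Pi_j+\Pi_jA_j[\Pi_j,\phi]-[\Pi_j,\phi]. \]

For (c) we use (\ref{eq:id2}). The first term converges by (a), and by (b) for
$\Omega=M$. For the second, repeat the last two paragraphs with
$L_j=(1-\Pi_j)\phi\Pi_j^M$, applying Lemma \ref{lem:split} to $\Omega=M$. We still
have $\phi^ju_j'\in W_0^m(\Omega)$, because $\supp\phi^j\subset\Omega$ for large
$j$.
\QED

\section{The main results}\label{sec:main}

\begin{theorem}\label{thm:fred}
Let $\Omega$ satisfy {\rm (H)}. Then $P_\Omega$ is Fredholm if and only if $P$ and
$P^*$ satisfy {\rm (M)} and $T_y$ is invertible for every boundary model $y$. In
that case $T_y$ is invertible for all $y\in\YY$, and the inverses are uniformly
bounded.
\end{theorem}

Assume now that $P_\Omega$ is Fredholm. The subspaces $\Lh_{x,r}$ and $\Lh$ form a
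real vector bundle $F_\ZZ$ over $\ZZ$. We write $F_\YY$ and $F_r$ for the total
spaces of its restrictions to $\YY$ and to $M\times\{r\}$. Because
$T_xM\oplus\Lh_{x,r}=\Lg$, the manifold $F_r$ is parallelized, and is oriented by
an orientation of $\Lg$. We use $K$-theory with compact supports. The complement
of $F_\YY$ in $F_\ZZ$ is homeomorphic to $F_1\times(0,1]$, whose $K$-theory
vanishes. So restriction defines a {\em specialization map}
\[ {\rm sp}\;\colon\; K^1(F_\YY)\cong K^1(F_\ZZ)\to K^1(F_1). \]

Since $\dim\Lg$ is odd, there is a smooth map $b\colon\Lg\to U(p)$, equal to $1$
outside a ball of radius $\varepsilon$ about $0$, with $\int_\Lg\Ch(b)=1$. This is
the Bott element. We take $\varepsilon$ small, and in particular less than half
the injectivity radius of every $g_r$.

For $z\in\ZZ$, let $(N_z,g_z,o_z)$ be $(M,g_r,x)$ if $z=(x,r)$, and $(N,g,o)$ if
$z\in\YY$. The Riemannian logarithm $\log_w$ at a point $w\in N_z$ takes values in
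$T_wN_z$, which is a subspace of $\Lg$. For $(z,h)\in F_\ZZ$ define a function on
$N_z$ by
\[ b_{z,h}(w)=b(h-\log_{o_z}w), \]
extended by $1$ outside the $\varepsilon$-ball about $o_z$. It is identically $1$
if $|h|\ge\varepsilon$. Our cocycle is the family of invertible operators
\[ a(P)_{y,h}=b_{y,h}\,T_y^{-1}\,b_{y,h}^{-1}\,T_y
\quad\mbox{on } L^2(N,V_x)\otimes\CC^p,\qquad (y,h)\in F_\YY. \]

The spaces $L^2(M,V)$ and $L^2(N,V_x)$ form a continuous field over $\ZZ$, as
follows. Take $v\in\Lg$, a test function $\eta$ supported in the
$\varepsilon$-ball of $\Lg$, and a continuous section $e$ of $V$. They define a
section of the field, with values
\[ c_{x,r}^{1/2}\,\eta(\log_w\cdot)\,e\quad(w=\exp(X^r(v))x),\qquad
   \eta(\log_w\cdot)\,e(x)\quad(w=o\exp v) \]
at $(x,r)$ and at $y$. Along a blow-up sequence, $U_j$ applied to the first
converges in norm to the second. By (C), inner products of such sections are
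continuous. Together with $C_0(M\times(0,1],L^2(M,V))$ they span a dense subspace
of each fiber, and so they define a continuous structure.

We prove in section \ref{sec:index} that $a(P)-1$ is a compactly supported
continuous section of the compact operators of this field, pulled back to $F_\YY$
and tensored with $\CC^p$. So there is a class
\[ [a(P)]\in K^1(F_\YY). \]

\begin{theorem}\label{thm:index}
Let $\Omega$ satisfy {\rm (H)}, and let $P_\Omega$ be Fredholm. Then
\[ \Index P_\Omega=\int_{F_1}\Ch({\rm sp}[a(P)]). \]
\end{theorem}

\noindent{\bf Remark.}
$F_1$ is a stable normal bundle of $M$. The Thom isomorphism turns
${\rm sp}[a(P)]$ into a class $[\sigma(P,\Omega)]\in K^0(T^*M)$, and the integral
into the Atiyah-Singer integral of the introduction.

As in [Er], the cocycle can be made finite dimensional. Embed the field as a
summand of the constant field $\ell^2$, and compress $a(P)$ to sufficiently many
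coordinates. Extend the resulting invertible matrix function to a neighborhood of
$F_\YY$ in $F_\ZZ$, keeping it equal to $1$ for $|h|\ge\varepsilon$. For small
$r$, the index is the Chern-Weil integral of a smooth approximation to its
restriction to $F_r$. The only operators that enter this recipe are the models
$T_y$.

\vskip 6pt
\noindent{\bf Example: twisted sublaplacians.}
Let $M^{2n+1}$ be a contact manifold with a global contact form, Reeb field $Z$,
and an adapted complex structure on the contact bundle $H$. Let $\sum X_i^2$ be a
sublaplacian for the associated metric. We consider the scalar operators
\[ P=\sum X_i^2+i\beta Z,\qquad\beta\in C^\infty(M,\CC), \]
with the normalizations of [Er]. Put
\[ \Lambda=\{\pm n,\pm(n+2),\ldots\},\qquad I=(-\infty,-n]\cup[n,\infty). \]
On a closed manifold, $P$ is Fredholm when $\beta$ avoids $\Lambda$. A boundary
fills the gaps in $\Lambda$.

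\begin{proposition}
Let $\Omega$ satisfy {\rm (H)}. Suppose that $\beta$ avoids $\Lambda$ on $\Omega$
and avoids $I$ on $\partial\Omega$. Then $P_\Omega$ is Fredholm, and
\[ \Index P_\Omega=\sum_{l\ge0}\int_\Omega
\Ch\left(\frac{n+2l-\chi\beta}{n+2l+\chi\beta}\right)\wedge
\Ch({\rm Sym}^lH^{1,0})\wedge{\rm Td}(M). \]
Here $\chi\in C_c^\infty(\Omega,[0,1])$ is any function equal to $1$ on
$\Omega\cap\beta^{-1}(I)$. For a smooth domain, the conditions on $\beta$ are also
necessary for the Fredholm property.
\end{proposition}
{\bf Proof.}
Terms of lower order are compact, so we may take $A=-(1+\beta A_0)$, where $A_0$
is hermitian and represents $-iZ$. On $\HH_y$ we then have
$T_y=-(1+\beta(x)B_D)$, where $B_D$ is the compression to $\HH_y$ of the
self-adjoint operator $B_N$. The spectrum of the harmonic oscillator shows that
$B_N$ has spectrum $\Lambda^{-1}\cup\{0\}$. Hence $\|B_D\|\le1/n$ for every $D$,
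and all boundary models are invertible. The estimate (M) holds for $P$ and $P^*$
because $\beta$ avoids $\Lambda$ on $\overline\Omega$ (see [FS], [Er]). By Theorem
\ref{thm:fred}, $P_\Omega$ is Fredholm.

The set $\CC\setminus I$ is star-shaped about $0$, so the linear homotopy from
$\beta$ to $\chi\beta$ preserves the hypotheses and the index. The operators
$1+\Pi\chi\beta A_0\Pi$ and $1+\Pi^M\chi\beta A_0\Pi^M$ differ by a compact
operator, by (\ref{eq:id2}). The index of the second is given by the formula for
twisted sublaplacians in [Er, section 6], which is the stated sum.

Conversely, let $\Omega$ be smooth and $P_\Omega$ Fredholm. The models with $D=N$
show that $\beta$ avoids $\Lambda$ on $\Omega$. At a noncharacteristic boundary
point there is a model in which $D$ is a vertical half-space. Choose coordinates
with $D=\{z_1>0\}$, in which the first two fields of an orthonormal frame are
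$\partial_{z_1}$ and $\partial_{z_2}+z_1\partial_t$. Take the Fourier transform in
$(z_2,t)$. We see that the spectrum of $B_D$ contains $\pm(\lambda(\xi)+n-1)^{-1}$
for all real $\xi$, where $\lambda(\xi)$ is the lowest Dirichlet eigenvalue of
$-\partial_z^2+(z-\xi)^2$ on $z>0$. The function $\lambda$ is continuous with
range $(1,\infty)$. So the spectrum of $B_D$ is $[-1/n,1/n]$.

The uniform bound in Theorem \ref{thm:fred} now gives $|1+\tau\beta(x)|\ge c>0$
for $|\tau|\le1/n$ and all noncharacteristic $x\in\partial\Omega$. These points
are dense in $\partial\Omega$, because $H$ has no integral hypersurface. So
$\beta$ avoids $I$ on $\partial\Omega$.
\QED

\noindent{\bf Example: an obstruction at a characteristic point.}
The models at characteristic points cannot be omitted from Theorem
\ref{thm:fred}. On the two-torus take $X_1=\partial_1$ and
$X_2=\sin x_1\,\partial_2$, and let
\[ P=X_1^2+X_2^2+i\beta[X_1,X_2], \]
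with $\beta$ constant and not an odd integer. Then $P$ and $P^*$ are maximally
hypoelliptic [Mo1, section 1]. Let $\Omega$ be a small disc about the origin. Its
boundary has two characteristic points, both on the line $x_1=0$. At all other
boundary points $P$ is elliptic with real principal symbol, so the classical
Lopatinskii condition holds.

At the lower characteristic point there is a model with $Y_1=\partial_1$,
$Y_2=x_1\partial_2$ and $D=\{x_2>cx_1^2\}$, $c>0$. As before,
$T_y=-(1+\beta B_D)$ on $\HH_y$, where now $A_0$ has eigenvalues $\pm1$. The top
of the spectrum of $B_N$ is $1$. The same is true of $B_D$, because every test
function can be translated into $D$ in the $x_2$ direction. If $B_DJ_yv=J_yv$,
then $A_0J_yv=J_yv$, which means that $(\partial_1\pm ix_1\partial_2)v=0$ for one
choice of sign. Such a $v$ is analytic for $x_1\ne0$ and vanishes off $D$, so
$v=0$. Thus $1$ is not an eigenvalue of $B_D$, and therefore it is not isolated in
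the spectrum. So there are values $\beta\in(-3,-1)$ for which $T_y$ is not
invertible, and $P_\Omega$ is not Fredholm.

\section{Proof of the Fredholm criterion}

Suppose that $P_\Omega$ is Fredholm. Then
$\|u\|_m\le C(\|P_\Omega u\|+\|u\|_0)$, and
$\|P_\Omega u\|\le\|Pu\|_{W^{-m}(M)}$. This gives (M), and the same argument
applies to $P^*$. We also have $\|f\|\le C\|Tf\|+\|Sf\|$ with $S$ of finite rank.
Conjugate by $U_j$, and use (\ref{eq:cpt}) and Proposition \ref{prop:conv}(a). We
obtain $\|f\|\le C\|T_yf\|$ for every $y\in\YY$, and likewise for $T_y^*$. This
proves necessity, and the last sentence of Theorem \ref{thm:fred}.

For sufficiency we have to localize approximate solutions. Put
\[ \JJ u=(d^{|\alpha|-m}\nabla^\alpha u)_{|\alpha|\le m},\qquad
\tn{u}=\|\JJ u\|. \]
By (H) this is an equivalent norm on $W_0^m(\Omega)$. Let $\tn{\cdot}_*$ be the
dual norm, and put $\omega(u)=\tn{P_\Omega u}_*/\tn{u}$ for $u\ne0$. We have
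$\ang{Pu,v}=\ang{A'\JJ u,\JJ v}$ with $A'$ a bounded matrix function, so $\omega$
is bounded. Call a subset of $\Omega$ {\em $R$-small} if any two of its points
satisfy
\[ d(x')\le R\,d(x),\qquad\dist(x,x')\le R\,d(x). \]

\begin{lemma}\label{lem:loc}
For each $\epsilon>0$ there is an $R$ with the following property. For every
nonzero $u\in C_c^\infty(\Omega,E)$ there is a nonzero
$u'\in C_c^\infty(\Omega,E)$ such that $\supp u'$ is an $R$-small subset of
$\supp u$, and $\omega(u')\le\omega(u)+\epsilon$.
\end{lemma}
{\bf Proof.}
For $i\ge1$ take a cutoff from (S3) that is $1$ on $\{d\le2^{-i-1}\}$ and $0$ on
$\{d\ge2^{-i}\}$. Their sum $\ell$ is smooth on $\Omega$. It satisfies
$|\ell+\log_2d|\le C$, and $|X^\alpha\ell|\le Cd^{-|\alpha|}$ for
$1\le|\alpha|\le m$.

Choose a real $\eta\in C_c^\infty(-1,1)$ with $\sum_l\eta(t-l)^2=1$, the sum
running over the integers. For large $L$ put $\eta_l=\eta(\ell/L-l)$. On
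$\supp\eta_l$ the function $d$ varies by a factor of at most $C4^L$. Let $\rho_l$
be $L$ times its maximum there. If $\rho_l\le1$, multiply $\eta_l$ by the members
of a partition from (S3) at scale $\rho_l$. Otherwise leave it unchanged. We
obtain a locally finite family $\phi_i\in C_c^\infty(\Omega)$ with
\[ \sum\phi_i^2=1,\qquad
\sum|X^\alpha\phi_i|^2\le CL^{-2}d^{-2|\alpha|}\quad(1\le|\alpha|\le m). \]
The supports are $R$-small, with $R$ depending only on $L$. (When $\rho_l>1$, this
holds because $M$ has finite diameter.)

By the Leibniz rule, $\JJ(\phi_iu)=(\phi_i+C_i)\JJ u$, where the matrix functions
$C_i$ satisfy $\sum|C_i|^2\le CL^{-2}$ pointwise. Therefore
\[ \Big(\sum\tn{\phi_iu}^2\Big)^{1/2}\ge(1-C/L)\tn{u}. \]
Take finitely many test sections $v_i$ with $\sum\tn{v_i}^2=1$, and put
$v=\sum\phi_iv_i$. The pointwise Cauchy-Schwarz inequality gives
$\tn{v}\le1+C/L$, and
\[ \Big|\sum\ang{P\phi_iu,v_i}-\ang{Pu,v}\Big|
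=\Big|\sum\ang{(A'C_i-C_i^*A')\JJ u,\JJ v_i}\Big|\le\frac CL\tn{u}. \]
Taking the supremum over the $v_i$, we find
\[ \Big(\sum\tn{P_\Omega\phi_iu}_*^2\Big)^{1/2}
\le(1+C/L)\tn{P_\Omega u}_*+\frac CL\tn{u}. \]
So some nonzero $\phi_iu$ has $\omega(\phi_iu)\le\omega(u)+C/L$.
\QED

Now assume (M) for $P$ and $P^*$, and assume that the boundary models are
invertible. The hypotheses are symmetric in $P$ and $P^*$. So it is enough to show
that $P_\Omega$ has finite dimensional kernel and closed range. If it does not,
there are $u_j\in C_c^\infty(\Omega,E)$ with $\|u_j\|_m=1$, $u_j\to0$ weakly, and
$P_\Omega u_j\to0$.

Let $\chi\in C_c^\infty(\Omega)$. Multiplication by $\chi$ maps $W^m(M)$ into
$W_0^m(\Omega)$, and $[P,\chi]\colon W^m\to W^{-m}$ is compact. Hence
$P\chi u_j\to0$ in $W^{-m}(M)$, and $\|\chi u_j\|_m\to0$ by (M). If $\Omega=M$
this is already a contradiction. Otherwise, after cutting off and passing to a
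subsequence, we may assume that
\[ \supp u_j\subseteq\{d\le1/j\},\qquad\omega(u_j)\to0. \]

Let $R_l$ be the constant of Lemma \ref{lem:loc} for $\epsilon=2^{-l}$. As in
[LS], we apply the lemma to $u_j$ repeatedly, with $l=j,j-1,\ldots,0$. This yields
sections $u_{j,l}$ with $R_l$-small supports, normalized by $\|u_{j,l}\|_m=1$,
such that
\[ \supp u_{j,0}\subseteq\cdots\subseteq\supp u_{j,j}\subseteq\supp u_j,\qquad
\omega(u_{j,l})\le\omega(u_j)+2^{1-l}. \]
Choose $x_j\in\supp u_{j,0}$ and put $r_j=d(x_j)$. Pass to a blow-up sequence. Its
limit $y$ is a boundary model, by (S2), and it does not depend on $l$.

Fix $l$, and put $f_j=U_jJu_{j,l}$. On the support of $u_{j,l}$ we have
$\dist(x_j,\cdot)\le R_lr_j$ and $d\ge r_j/R_l$. So for large $j$ the $f_j$ are
supported in one compact subset of $D$. Choose $\phi\in C_c^\infty(D,[0,1])$ equal
to $1$ on that subset. Along a subsequence, $f_j$ converges weakly to some
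$f\in\HH_y$, and
\[ \|T_yf\|\le\limsup_j\|\Pi_jA_jf_j\|\le C2^{-l}. \]

It remains to bound $\|f\|$ from below. We have
$\|Pu\|_{W^{-m}(M)}=\|\Pi^MAJu\|$, and $\|u_{j,l}\|_0\to0$ by (H). So (M) gives
\[ 1\le C\|\Pi_jA_jf_j\|+C\|(\Pi_j^M-\Pi_j)\phi A_jf_j\|+o(1). \]
By Proposition \ref{prop:conv}(c), the vector in the second term converges in norm
to $(\Pi^N-\Pi_y)\phi A(x)f$. Therefore $1\le C(2^{-l}+\|f\|)$. All the constants
$C$ are independent of $l$. Letting $l\to\infty$, we see that $T_y$ is not bounded
below. This contradiction proves Theorem \ref{thm:fred}.
\QED

\section{Proof of the index formula}\label{sec:index}

We extend the cocycle $a(P)$ from $\YY$ to $\ZZ$, and then identify its
restriction to $r=1$.

Let $\pi$ and $\pi'$ be the projections onto $\ker T$ and $\ker T^*$. Let $Q$ be
the partial inverse of $T$, so that $QT=1-\pi$. The operator
\[ \hat T\;\colon\; L^2(M,V)\oplus\ker T^*\to L^2(M,V)\oplus\ker T,\qquad
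\hat T(f,e)=(Tf+e,\pi f), \]
is invertible, with $\hat T^{-1}(f,e)=(Qf+e,\pi'f)$. We tensor all spaces with
$\CC^p$. For $z\in M\times(0,1]$ let $\hat b_{z,h}=b_{z,h}\oplus1$, on either of
the two sums, and put
\[ \hat a_{z,h}=\hat b_{z,h}\hat T^{-1}\hat b_{z,h}^{-1}\hat T
=1+\hat b_{z,h}\hat T^{-1}[\hat b_{z,h}^{-1},\hat T]. \]
This is a norm continuous family of invertible operators. Each differs from $1$ by
a compact operator, and equals $1$ if $|h|\ge\varepsilon$. For $y\in\YY$ put
$\hat a_{y,h}=a(P)_{y,h}\oplus1$, where the second summand is again
$\ker T^*\otimes\CC^p$.

\begin{proposition}\label{prop:cont}
$\hat a-1$ is a continuous section of the field of compact operators over
$F_\ZZ$.
\end{proposition}
{\bf Proof.}
Let $z_j$ be a blow-up sequence with limit $y$, let $h_j\to h$, and write
$b^j=b_{z_j,h_j}$. The functions $b^j\circ\Phi_j$ converge uniformly to $b_{y,h}$,
and they equal $1$ outside one compact set. Proposition \ref{prop:conv}(b) gives
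\[ U_j[(b^j)^{-1},T]U_j^{-1}\to[b_{y,h}^{-1},T_y] \]
in norm, and the limit is compact. The other nonzero entries of the matrix
$[(\hat b^j)^{-1},\hat T]$ are $((b^j)^{-1}-1)\pi'$ and $\pi(1-(b^j)^{-1})$. They
tend to $0$ in norm, because $\pi$ and $\pi'$ have finite rank and the support of
$b^j-1$ shrinks to a point.

By (\ref{eq:cpt}), $\pi_j$ and $\pi_j'$ tend to $0$ strongly. Hence, for every
$f$,
\[ Q_jT_yf=Q_j(T_y-T_j)f+f-\pi_jf\to f. \]
So $Q_j\to T_y^{-1}$ strongly. If a bounded sequence converges strongly, and is
multiplied on the right by a sequence that converges in norm to a compact
operator, then the product converges in norm. Therefore
\[ (U_j\oplus1)\,\hat a_{z_j,h_j}\,(U_j\oplus1)^{-1}\to\hat a_{y,h}
\quad\mbox{in norm.} \]

Now let $S$ be a finite sum of rank one operators built from the sections that
define the continuous structure, and from constant sections of $\ker T^*$. The
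same convergence holds for $S$. By (C), applied with the additional parameter $h$,
the function $\|\hat a-1-S\|$ is continuous on $F_\ZZ$. At any given point we can
make it arbitrarily small by the choice of $S$. So $\hat a-1$ is locally a uniform
limit of such sections $S$.
\QED

Proposition \ref{prop:cont} shows that $[a(P)]\in K^1(F_\YY)$ is defined, and that
it is the restriction of $[\hat a]\in K^1(F_\ZZ)$. Consequently
\[ {\rm sp}[a(P)]=[\hat a|_{F_1}]. \]

The operator $T$ is Fredholm and commutes with $C(M)$ modulo compact operators, so
it defines a class $[T]\in K_0(M)$. Let $\varrho$ denote the action of $C(M)$ on
$L^2(M,V)$, extended by zero on the finite dimensional summands. In Cuntz's
picture [Cu], $[T]$ is the quasihomomorphism
$(\varrho,\hat T^{-1}\varrho\,\hat T)$. Its value on $1\in K^0(M)$ is
$\dim\ker T-\dim\ker T^*$. Its slant product with the $K^1$ class of an invertible
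matrix function $u$ is represented by
$\varrho(u)\,(\hat T^{-1}\varrho(u)\hat T)^{-1}$. The functions $b_{z,h}$ with
$r=1$ define a class
\[ [{\bf b}]\in K^1(F_1\times M),\qquad{\bf b}(x,h,w)=b(h-\log_xw), \]
and we conclude that
\[ [\hat a|_{F_1}]=[{\bf b}]/[T]. \]

Fix $w\in M$. The derivative of $(x,h)\mapsto h-\log_xw$ at $(w,0)$ is the
isomorphism $T_wM\oplus\Lh_{w,1}=\Lg$ that orients $F_1$. Also,
$|h-\log_xw|^2=|h|^2+\dist_{g_1}(x,w)^2$. Since $\varepsilon$ is small, this map
is therefore an orientation preserving diffeomorphism from a neighborhood of
$(w,0)$ onto the $2\varepsilon$-ball in $\Lg$, and ${\bf b}=1$ outside that
neighborhood. These diffeomorphisms depend smoothly on $w$. Hence integration over
the factor $F_1$ sends $\Ch({\bf b})$ to the constant $\int_\Lg\Ch(b)=1$ in
$H^*(M)$. The Chern character respects slant products, so
\[ \int_{F_1}\Ch({\rm sp}[a(P)])
=\Big\langle\int_{F_1}\Ch({\bf b}),\,\Ch[T]\Big\rangle
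=\ang{1,[T]}=\Index P_\Omega. \]
This proves Theorem \ref{thm:index}.
\QED

\section*{References}

\newcommand{\rf}[1]{\par\vskip3pt\noindent\hangindent1em[#1]\ }

\rf{AB} M.\ F.\ Atiyah and R.\ Bott,
{\sl The index problem for manifolds with boundary},
Differential Analysis (Bombay, 1964), Oxford Univ.\ Press, 175--186.

\rf{AMY} I.\ Androulidakis, O.\ Mohsen and R.\ Yuncken,
{\sl A pseudodifferential calculus for maximally hypoelliptic operators and the
Helffer-Nourrigat conjecture}, arXiv:2201.12060.

\rf{BE} P.\ Baum and E.\ van Erp,
{\sl $K$-homology and index theory on contact manifolds},
Acta Math.\ 213 (2014), 1--48.

\rf{CNQ} C.\ Carvalho, V.\ Nistor and Y.\ Qiao,
{\sl Fredholm conditions on non-compact manifolds: theory and examples},
arXiv:1703.07953.

\rf{Cu} J.\ Cuntz, {\sl A new look at $KK$-theory}, $K$-Theory 1 (1987), 31--51.

\rf{ER} D.\ E.\ Edmunds and J.\ R\'akosn\'{\i}k,
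{\sl On a higher-order Hardy inequality}, Math.\ Bohem.\ 124 (1999), 113--121.

\rf{Er} E.\ van Erp,
{\sl The Atiyah-Singer index formula for subelliptic operators on contact
manifolds, Part II}, Ann.\ of Math.\ 171 (2010), 1683--1706.

\rf{FS} G.\ B.\ Folland and E.\ M.\ Stein,
{\sl Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg
group}, Comm.\ Pure Appl.\ Math.\ 27 (1974), 429--522.

\rf{GK} M.\ Goffeng and A.\ Kuzmin,
{\sl Index theory of hypoelliptic operators on Carnot manifolds},
arXiv:2203.04717.

\rf{Haj} P.\ Haj\l asz, {\sl Pointwise Hardy inequalities},
Proc.\ Amer.\ Math.\ Soc.\ 127 (1999), 417--423.

\rf{Ham} R.\ Hamilton,
{\sl A compactness property for solutions of the Ricci flow},
Amer.\ J.\ Math.\ 117 (1995), 545--572.

\rf{Ho} L.\ H\"ormander,
{\sl Hypoelliptic second order differential equations},
Acta Math.\ 119 (1967), 147--171.

\rf{Je1} D.\ Jerison,
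{\sl The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I, II},
J.\ Funct.\ Anal.\ 43 (1981), 97--142 and 224--257.

\rf{Je2} D.\ Jerison,
{\sl The Poincar\'e inequality for vector fields satisfying H\"ormander's
condition}, Duke Math.\ J.\ 53 (1986), 503--523.

\rf{Ka} G.\ Kasparov,
{\sl Equivariant $KK$-theory and the Novikov conjecture},
Invent.\ Math.\ 91 (1988), 147--201.

\rf{Ko} V.\ A.\ Kondrat'ev,
{\sl Boundary value problems for elliptic equations in domains with conical or
angular points}, Trudy Moskov.\ Mat.\ Obshch.\ 16 (1967), 209--292.

\rf{LS} M.\ Lindner and M.\ Seidel,
{\sl An affirmative answer to a core issue on limit operators},
J.\ Funct.\ Anal.\ 267 (2014), 901--917.

\rf{Mo1} O.\ Mohsen,
{\sl On the index of maximally hypoelliptic differential operators},
arXiv:2201.13049.

\rf{Mo2} O.\ Mohsen,
{\sl Tangent groupoid and tangent cones in sub-Riemannian geometry},
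preprint, 2022.

\rf{Mos} U.\ Mosco,
{\sl Convergence of convex sets and of solutions of variational inequalities},
Adv.\ Math.\ 3 (1969), 510--585.

\rf{NSW} A.\ Nagel, E.\ M.\ Stein and S.\ Wainger,
{\sl Balls and metrics defined by vector fields I},
Acta Math.\ 155 (1985), 103--147.

\rf{RS} L.\ P.\ Rothschild and E.\ M.\ Stein,
{\sl Hypoelliptic differential operators and nilpotent groups},
Acta Math.\ 137 (1976), 247--320.

\rf{St1} B.\ Street, {\sl Maximal Subellipticity}, De Gruyter, 2023.

\rf{St2} B.\ Street,
{\sl Function spaces and trace theorems for maximally subelliptic boundary value
problems}, arXiv:2510.12775.

\rf{St3} B.\ Street,
{\sl A priori estimates for maximally subelliptic quadratic forms},
arXiv:2602.02441.

\end{document}
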